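\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\CAT}{{\sf CAT}}
\newcommand{\Bl}{{\rm Bl}}

\title{Normed tangents and rectifiability of geodesically complete metric spaces with semiconvex distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a locally compact metric space whose geodesics can be prolonged and whose squared distance functions are semiconvex along them. We prove that it has a unique tangent at every point, and that this tangent is a normed space outside a rectifiable set of codimension one. The topological and Hausdorff dimensions agree, the top-dimensional Hausdorff measure is locally finite, and an open dense subset is a Lipschitz manifold. This extends theorems of Lytchak-Nagano to a setting without triangle comparison, Busemann convexity or uniqueness of geodesics. The proof identifies a neighbourhood of each point with the set of minimal elements of a convex subset of $\R^m$, and then iterates blow-ups.
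\end{abstract}

\tableofcontents

\section{Introduction}

An upper curvature bound in the sense of Alexandrov does not by itself make a metric space regular: compact trees can have arbitrarily large Hausdorff dimension. The picture changes for locally compact spaces in which geodesics can be prolonged. For these, Lytchak-Nagano \cite{LN} showed that the topological and Hausdorff dimensions agree, that the space is stratified by rectifiable sets according to the Euclidean factor of its tangent cones, and that an open dense part of it is a Lipschitz manifold.

Since a $\CAT(\kappa)$ normed space is Hilbertian, this theory leaves out Finsler geometry. The classical substitute is Busemann's condition, which asks that the distance between any two affinely parametrized geodesics be convex. The dimension of such spaces was studied by Kleiner \cite{Kleiner}, and their topological regularity by Andreev \cite{Andreev} and Fujioka-Gu \cite{FG}. Recently Fujioka-Tashiro \cite{FT} obtained rectifiability and almost everywhere unique normed tangents for Busemann spaces with a non-collapsed measure contraction property. For the opposite curvature bound see Han-Yin \cite{HY}.

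Busemann's condition is still very rigid. By a theorem of Ivanov-Lytchak \cite{IL}, a smooth Finsler manifold satisfies it locally only if it is a Berwald space. What does hold in every smooth reversible Finsler manifold is the local convexity of the squared distance \emph{from a point}, and Ohta \cite{Ohta07,Ohta09} studied a uniform version of this property as a Finslerian upper curvature bound.

It is natural to ask whether convexity of this weaker kind suffices for the structure theory of \cite{LN}. As far as we know this has been open, even for uniformly convex spaces. The difficulty is that the hypothesis does not compare two geodesics $\gamma,\sigma$ issuing from the same point. One thus loses the monotonicity of $\sfd(\gamma_t,\sigma_t)/t$, which in the $\CAT(0)$ and Busemann settings provides both the tangent cones and Lipschitz contractions. We give a positive answer in the following class, where only semiconvexity is required, and only along some of the geodesics. A geodesic is an isometric embedding of an interval.

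\begin{definition}\label{def:main}
A separable metric space $(X,\sfd)$ without isolated points is a \emph{geodesically complete semiconvex space} if for every $o\in X$ there are $\rho>0$ and $\lambda\ge0$ with the following properties. The closed ball $\bar B_{5\rho}(o)$ is compact, and for any two distinct points $x,y\in B_\rho(o)$ there is a geodesic $\gamma:[0,4\rho]\to X$ with $\gamma_0=x$ and $\gamma_{\sfd(x,y)}=y$ such that
\begin{equation}\label{eq:semiconvex}
t\mapsto \sfd^2(q,\gamma_t)+\lambda t^2\quad\text{is convex for every }q\in\bar B_{5\rho}(o).
\end{equation}
\end{definition}

The class contains the spaces of \cite{LN} and the locally compact, geodesically complete Busemann spaces. It also contains proper spaces with a convex consistent bicombing \cite{DL} whose geodesics extend, all Hilbert geometries and all smooth reversible Finsler manifolds. Ohta's uniformly convex spaces belong to it when they are locally compact and their geodesics can be prolonged. The last condition is automatic for topological manifolds, see Remark \ref{rem:manifold}.

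We need some terminology. A set is \emph{countably $k$-rectifiable} if it is covered, with no exceptional null set, by countably many Lipschitz images of subsets of $\R^k$. A normed space $V$ \emph{acts by translations} on $(Y,\sfd_Y)$ if the additive group of $V$ acts by isometries and $\sfd_Y(y,y+v)=\|v\|$ for all $y\in Y$ and $v\in V$. For a complete $\CAT(0)$ space this amounts to splitting off $V$ as a Euclidean factor \cite[II.6.15]{BH}. Finally, $M^k_\eps$ is the set of points of $X$ having an open neighbourhood which is $(1+\eps)$-bi-Lipschitz to an open subset of a $k$-dimensional normed space, and $M_\eps:=\bigcup_kM^k_\eps$.

\begin{theorem}\label{thm:main}
Let $(X,\sfd)$ be a geodesically complete semiconvex space.
\begin{enumerate}[(i)]
\item Every point has a compact neighbourhood which is bi-Lipschitz to a Lipschitz retract of some $\R^m$. In particular $X$ is locally finite dimensional.
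\item For every $x\in X$ the spaces $(X,t^{-1}\sfd,x)$ converge, as $t\downarrow0$, in the pointed Gromov-Hausdorff sense. The limit $T_xX$ admits dilations of every factor about its base point.
\item For every $k\ge0$ and every $x$ outside a countably $k$-rectifiable set, a normed space of dimension $k+1$ acts on $T_xX$ by translations.
\item For every $\eps>0$ the set $M_\eps$ is open and dense. The tangent $T_xX$ is a normed space if and only if $x\in\bigcap_{\eps>0}M_\eps$.
\end{enumerate}
Assume in addition that $X$ has finite topological dimension $n$. Then:
\begin{enumerate}[(i)]
\setcounter{enumi}{4}
\item Outside a countably $(n-1)$-rectifiable set, $T_xX$ is an $n$-dimensional normed space.
\item For every compact $K\subset X$ and $\eps>0$ there is a constant $c$ such that, whenever $0<r\le R$ and $A\subset K$ is an $r$-separated set of diameter at most $R$,
\[
\#A\le c\,(R/r)^n,\qquad\text{and}\qquad \#A\le c\,(R/r)^{n-1}\quad\text{if }A\cap M^n_\eps=\emptyset.
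\]
In particular $X$ has Hausdorff dimension $n$, the measure $\HH^n$ is locally finite, and $X\setminus M^n_\eps$ has locally finite $\HH^{n-1}$-measure.
\end{enumerate}
\end{theorem}

Definition \ref{def:main} passes to open subsets. So by (i), the last two items apply near every point.

The proof runs as follows. Finitely many distance functions, after a small correction, give an almost isometric map $F$ from a neighbourhood $D$ of a given point into $\ell^m_\infty$, whose coordinates are convex along geodesics. Convexity makes $C:=F(D)+\R^m_+$ a convex set. Prolongation of geodesics forces $F(D)$ to be \emph{exactly} the set of minimal elements of $C$. The missing monotonicity is then supplied by that of the sets $t^{-1}(C-u)$, $u\in C$, and the singular strata of $X$ are controlled by those of $C$. If a conical blow-up is not a linear subspace, blowing up once more produces a new direction of translation invariance. After finitely many steps we reach a normed space, and this yields a nearby open set of manifold points. The dimension of all blow-ups is thereby bounded, and compactness turns this bound into the estimates in (vi).

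Several ingredients come from earlier work. Embeddings by finitely many distance functions were used by Berestovskii \cite{Ber}, and in an almost isometric form in \cite{LN}. Minimal elements of convex sets appear in the construction of tight spans \cite{Dress}. The convex set generated by an array of convex functions is used in \cite{AKP} to study Kleiner's barycentric simplices \cite{Kleiner}. The new point here is that the minimal elements describe a whole neighbourhood, in a bi-Lipschitz way. Iterating blow-ups and gaining a line each time is the scheme by which Euclidean tangents are found under lower Ricci bounds in \cite{CC,GMR}. Proposition \ref{prop:reg} is a version of the strainer argument of \cite{BGP,LN}, and Lemma \ref{lem:singular} is a classical fact on convex sets \cite{AK,AAC}. We include the proofs of all of these steps.

\section{Preliminaries}

\subsection{Straight geodesics}

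All the statements of Theorem \ref{thm:main} are local. We therefore fix $o,\rho,\lambda$ as in Definition \ref{def:main} and put $U:=B_\rho(o)$ and $W:=\bar B_{5\rho}(o)$. A geodesic in $W$ is called \emph{straight} if it satisfies \eqref{eq:semiconvex}. Restrictions of straight geodesics are straight.

Let $\gamma$ be straight, let $q\in W$, and suppose that $h(t):=\sfd(q,\gamma_t)\ge a>0$ for all $t$. Put $\alpha:=h(t+s)-h(t)$ and $\beta:=h(t-s)-h(t)$. Then \eqref{eq:semiconvex} gives $2h(t)(\alpha+\beta)+\alpha^2+\beta^2\ge-2\lambda s^2$. As $|\alpha|,|\beta|\le s$, it follows that
\begin{equation}\label{eq:second}
h(t+s)+h(t-s)-2h(t)\ge-\frac{1+\lambda}{a}\,s^2 .
\end{equation}
Thus $h(t)+\frac{1+\lambda}{2a}t^2$ is convex. If $\gamma$ is defined on $[0,T]$, we deduce that
\begin{equation}\label{eq:slope}
\frac{h(s)-h(0)}{s}\le\frac{h(T)-h(0)}{T}+\frac{(1+\lambda)T}{2a},\qquad\forall s\in(0,T].
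\end{equation}

\begin{remark}\label{rem:manifold}
Let $X$ be a topological manifold without boundary. Suppose that $W$ is compact and that any two points of $W$ are joined by a unique geodesic. Then every non-constant geodesic starting at $x\in U$ can be prolonged up to length $4\rho$, by the argument of \cite[II.5.12]{BH}. Indeed, a longest prolongation of length at most $4\rho$ exists by compactness. If it ended at a point $y\in B:=B_{4\rho}(x)$, the contraction along geodesics towards $x$ would make both $B$ and $B\setminus\{y\}$ contractible. The local homology of $X$ at $y$ would then vanish.
\end{remark}

\subsection{Convergence of sets and of distances}

On $\R^m$ we write $|\cdot|$ for the sup norm and $|\cdot|_2$ for the Euclidean one. Convergence of closed sets is meant in the sense of Kuratowski. This convergence is metrizable, and the closed sets containing $0$ form a compact space \cite[Chapter 4]{RW}.

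A \emph{marked set} is a closed set $Q\subset\R^m$ containing $0$, together with a distance $\sfd_Q$ such that
\begin{equation}\label{eq:marked}
\tfrac12|a-b|\le\sfd_Q(a,b)\le2|a-b|,\qquad\forall a,b\in Q.
\end{equation}
Marked sets $Q_i$ converge to $Q$ if the graphs of their distances converge in $\R^{2m+1}$. Equivalently, $Q_i\to Q$ and $\sfd_{Q_i}(a_i,b_i)\to\sfd_Q(a,b)$ whenever $a_i\to a$ and $b_i\to b$. By \eqref{eq:marked} the distances are equi-Lipschitz, so marked sets form a compact metrizable space. Their convergence implies the pointed Gromov-Hausdorff convergence of $(Q_i,\sfd_{Q_i},0)$.

\subsection{Convex sets and their minimal elements}

Let $C\subset\R^m$ be closed and convex and let $u\in C$. As $t\downarrow0$ the sets $t^{-1}(C-u)$ increase, and they converge to the tangent cone $T_uC$. Its polar is the normal cone
\[
N_uC:=\{\xi\in\R^m:\ \xi\cdot(w-u)\le0\ \ \forall w\in C\}.
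\]
The linear span of $N_uC$ is the orthogonal complement of the subspace $T_uC\cap(-T_uC)$. For a closed convex cone $N$ and $0\le p\le m$ we put
\[
a_p(N):=\max\big\{|\xi_1\wedge\dots\wedge\xi_p|_2:\ \xi_i\in N,\ |\xi_i|_2\le1\big\},
\]
with $a_0(N):=1$. Thus $a_p(N)>0$ if and only if $\dim N\ge p$.

\begin{lemma}[Singular points of convex sets]\label{lem:singular}
The set $\{u\in C:\dim N_uC\ge p\}$ is countably $(m-p)$-rectifiable. Moreover, let $0<r\le R$ and let $u_1,\dots,u_J\in C$ have mutual Euclidean distances in $[r,R]$. If $a_p(N_{u_i}C)\ge a>0$ for all $i$, then $J\le c(m)\,a^{-1}(R/r)^{m-p}$.
\end{lemma}

\begin{proof}
The nearest point projection $\pi:\R^m\to C$ is $1$-Lipschitz for $|\cdot|_2$, and $\pi^{-1}(u)=u+N_uC$. A convex set of dimension at least $p$ meets an affine $(m-p)$-plane spanned by rational points. So the first set is covered by the images under $\pi$ of these countably many planes.

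For the second claim, $\pi^{-1}(u_i)$ contains a $p$-dimensional parallelepiped with vertex $u_i$, edges of length at most $R$ and $p$-volume at least $aR^p$. These parallelepipeds are at mutual distance at least $r$, because $\pi$ is $1$-Lipschitz. Their $r/3$-neighbourhoods are therefore disjoint. Each has volume at least $c'(m)\,aR^pr^{m-p}$, and all of them lie in a ball of radius $(p+2)R$.
\end{proof}

We write $u\le v$ if $v-u\in\R^m_+:=[0,\infty)^m$.

\begin{definition}[Frontiers]
A non-empty closed set $P\subset\R^m$ is a \emph{frontier} if $C(P):=P+\R^m_+$ is convex and
\begin{equation}\label{eq:anti}
\max_j\,(u_j-v_j)\ge\tfrac12|u-v|,\qquad\forall u,v\in P.
\end{equation}
\end{definition}

By \eqref{eq:anti} no two distinct points of $P$ are comparable, so $P$ is the set of minimal elements of $C(P)$. Also by \eqref{eq:anti},
\begin{equation}\label{eq:below}
u,v\in P,\quad v\le w\qquad\Longrightarrow\qquad|v-u|\le2|w-u| .
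\end{equation}
In particular $C(P)$ is closed.

\begin{lemma}[Limits of frontiers]\label{lem:limits}
If $P_i$ are frontiers containing $0$ and $P_i\to Q$, then $Q$ is a frontier and $C(P_i)\to C(Q)$. If $P$ is a frontier and $u\in P$, then $t^{-1}(P-u)$ converges as $t\downarrow0$ to a frontier $P_u$. The set $P_u$ is a cone and $C(P_u)=T_uC(P)$.
\end{lemma}

\begin{proof}
Property \eqref{eq:anti} passes to the limit, and each point of $C(Q)$ is a limit of points of $C(P_i)$. Conversely, let $w_i\in C(P_i)$ converge to $w$ along a subsequence, and pick $v_i\in P_i$ with $v_i\le w_i$. By \eqref{eq:below} the $v_i$ are bounded along this subsequence, so $w\in C(Q)$. Hence $C(Q)$ is the limit of the convex sets $C(P_i)$, and it is convex.

It follows that any subsequential limit of $t^{-1}(P-u)$ is the set of minimal elements of the cone $T_uC(P)$. This proves the second claim.
\end{proof}

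If a frontier $Q$ is a cone, we denote by $L(Q):=C(Q)\cap(-C(Q))$ the largest linear subspace contained in $C(Q)$. Translations by elements of $L(Q)$ preserve $C(Q)$, and hence its minimal elements:
\begin{equation}\label{eq:invariant}
Q+L(Q)=Q.
\end{equation}

\begin{lemma}\label{lem:retract}
Every frontier $P\subset\R^m$ is a Lipschitz retract of $\R^m$.
\end{lemma}

\begin{proof}
Below, $c$ denotes constants depending only on $m$. For $z\in P$ put $\Pi(z):=z$. For $z\notin P$ let $\delta=\delta(z)$ be the distance from $z$ to $P$ in the sup norm, and let $\Pi(z)$ be the minimizer on $C(P)$ of
\[
\Phi_z(u):=\delta^2\sum_j\exp\big((u_j-z_j)/\delta\big).
\]
This function is strictly convex and strictly increasing in each variable. By \eqref{eq:below} its sublevel sets in $P$ are compact. So $\Pi(z)$ is well defined and belongs to $P$. Comparison with a point of $P$ nearest to $z$ gives $\Pi(z)_j\le z_j+(1+\log m)\delta$ for all $j$. Then \eqref{eq:below} yields $|\Pi(z)-z|\le c\,\delta(z)$.

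Let now $\delta(z')\le\delta(z)=:\delta$, and put $u:=\Pi(z)$ and $u':=\Pi(z')$. If $|z-z'|\ge\delta/2$, the last bound gives $|u-u'|\le c|z-z'|$. Otherwise $\delta(z')\ge\delta/2$, and the segment $[u,u']$ lies within distance $c\delta$ of $z$. On this segment $D^2\Phi_z\ge c^{-1}{\rm Id}$ and $|\nabla\Phi_z-\nabla\Phi_{z'}|\le c|z-z'|$. Minimality gives $\nabla\Phi_z(u)\cdot(u'-u)\ge0\ge\nabla\Phi_{z'}(u')\cdot(u'-u)$. Therefore
\[
c^{-1}|u'-u|^2\le\big(\nabla\Phi_z(u')-\nabla\Phi_{z'}(u')\big)\cdot(u'-u)\le c\,|z-z'|\,|u'-u|.\qedhere
\]
\end{proof}

\section{Proof of the main result}

We begin by representing $X$ locally as a frontier. We then show that iterated blow-ups lead to normed spaces, and that normed blow-ups produce manifold points. The last subsection combines these facts with Lemma \ref{lem:singular}.

\subsection{The space is locally a frontier}

\begin{definition}[Charts]
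Let $\eps\in(0,1/4]$ and let $\Omega\subset U$ be open. A map $F:\Omega\to\R^m$ is an \emph{$\eps$-chart} if each $F_j$ is convex along every straight geodesic contained in $\Omega$ and
\begin{equation}\label{eq:chart}
(1-\eps)\,\sfd(x,y)\le\max_j\big(F_j(x)-F_j(y)\big)\le(1+\eps)\,\sfd(x,y),\qquad\forall x,y\in\Omega.
\end{equation}
A \emph{chart} is a $1/4$-chart.
\end{definition}

It is essential that there is no absolute value in \eqref{eq:chart}. Exchanging $x$ and $y$, we see that the same bounds hold for $|F(x)-F(y)|$. If $F$ and $F'$ are charts, then their concatenation $(F,F')$ is a chart on the intersection of their domains.

\begin{proposition}[Existence of charts]\label{prop:charts}
For every $x_0\in U$ and $\eps\in(0,1/4]$ there is an $\eps$-chart defined on a neighbourhood of $x_0$.
\end{proposition}

\begin{proof}
Put $\eta:=\eps/2$, $\Lambda:=(1+\lambda)/\rho$ and $T:=\eta/\Lambda\le\rho/8$. Let $q_1,\dots,q_m$ be an $\eta T/4$-dense subset of the non-empty compact set $\{q\in W:\sfd(q,x_0)\ge3\rho\}$. Choose $r>0$ such that $\Omega:=B_r(x_0)\subset U$, $2r\le T$ and $4m\Lambda r\le\eta$. On $\Omega$ define
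\[
f_j:=\sfd(q_j,\cdot)-\sfd(q_j,x_0)+r\in(0,2r),\qquad\psi:=\sum_jf_j^2,\qquad F_j:=f_j+\Lambda\psi.
\]

Given distinct $x,y\in\Omega$, let $\gamma$ be as in Definition \ref{def:main}. Since $\sfd(\gamma_{4\rho},x_0)\ge3\rho$, there is $j$ with $\sfd(q_j,\gamma_{4\rho})\le\eta T/4$. The function $h(t):=\sfd(q_j,\gamma_t)$ is at least $\rho$ on $[0,T]$, and $h(T)-h(0)\le-T+\eta T/2$. Hence \eqref{eq:slope} with $s=\sfd(x,y)$ gives
\begin{equation}\label{eq:fj}
f_j(x)-f_j(y)\ge(1-\eta)\,\sfd(x,y).
\end{equation}
All the $f_j$ are $1$-Lipschitz, and $\Lambda\psi$ has Lipschitz constant at most $4m\Lambda r\le\eta$. This proves \eqref{eq:chart}.

Let now $\gamma$ be any straight geodesic in $\Omega$. Put $\alpha_j:=f_j(\gamma_{t+s})-f_j(\gamma_t)$ and $\beta_j:=f_j(\gamma_{t-s})-f_j(\gamma_t)$. By \eqref{eq:second} we have $\alpha_j+\beta_j\ge-\Lambda s^2$. By \eqref{eq:fj} both $\sum_j\alpha_j^2$ and $\sum_j\beta_j^2$ are at least $(1-\eta)^2s^2$. Therefore
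\[
\begin{split}
\psi(\gamma_{t+s})+\psi(\gamma_{t-s})-2\psi(\gamma_t)&=\sum_j\big(2f_j(\gamma_t)(\alpha_j+\beta_j)+\alpha_j^2+\beta_j^2\big)\\
&\ge\big(2(1-\eta)^2-4m\Lambda r\big)s^2\ \ge\ s^2 .
\end{split}
\]
So the continuous function $F_j\circ\gamma$ has non-negative second differences, and it is convex.
\end{proof}

\begin{proposition}[Charts have frontiers as images]\label{prop:frontier}
Let $F:\Omega\to\R^m$ be a chart and let $x_0\in\Omega$. Then $x_0$ has a compact neighbourhood $D\subset\Omega$ such that any two points of $D$ are joined by a straight geodesic in $D$, and $F(D)$ is a frontier.
\end{proposition}

\begin{proof}
Choose $s>0$ with $\bar B_{4s}(x_0)\subset\Omega$ and put
\[
D:=\{x\in\Omega:\ F_j(x)\le F_j(x_0)+s\ \ \forall j\}.
\]
By \eqref{eq:chart} we have $\bar B_{4s/5}(x_0)\subset D\subset\bar B_{4s/3}(x_0)$, so $D$ is a compact neighbourhood of $x_0$. A straight geodesic $\gamma$ joining $x,y\in D$ stays in $\bar B_{8s/3}(x_0)\subset\Omega$. By convexity,
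\begin{equation}\label{eq:jensen}
F(\gamma_{\theta\sfd(x,y)})\le(1-\theta)F(x)+\theta F(y),\qquad\forall\theta\in[0,1].
\end{equation}
This shows first that $\gamma$ stays in $D$, and then that $F(D)+\R^m_+$ is convex. Finally, \eqref{eq:anti} follows from \eqref{eq:chart}, since $(1-\eps)/(1+\eps)\ge3/5$.
\end{proof}

\subsection{Iterating blow-ups}

Let $F$ and $D$ be as in Proposition \ref{prop:frontier}, and put $P:=F(D)$. For $y\in D$ and $t>0$, let $P_{y,t}$ be the marked set $t^{-1}(P-F(y))$, with the distance transported from $t^{-1}\sfd$.

For $x$ in the interior of $D$, we denote by $\Bl(x)$ the collection of all limits of $P_{x_i,t_i}$ with $x_i\to x$ and $t_i\to0$. We call its elements \emph{blow-ups} at $x$. Each of them is a pointed Gromov-Hausdorff limit of the corresponding spaces $(X,t_i^{-1}\sfd,x_i)$, and it is a frontier by Lemma \ref{lem:limits}. Taking $x_i=x$ gives a blow-up with underlying set $P_{F(x)}$. Neither this cone nor $\Bl(x)$ depends on the choice of $D$.

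The collection $\Bl(x)$ is closed, by a diagonal argument. It is also invariant under rescaling and change of base point. Indeed, if $P_{x_i,t_i}\to Q$ and $t_i^{-1}(F(y_i)-F(x_i))\to a$, then $y_i\to x$ and $P_{y_i,st_i}\to s^{-1}(Q-a)$ for every $s>0$. Consequently
\begin{equation}\label{eq:iterate}
Q\in\Bl(x),\ a\in Q\quad\Longrightarrow\quad\text{the cone $Q_a$, with a suitable distance, belongs to $\Bl(x)$.}
\end{equation}

\begin{lemma}[Splitting]\label{lem:split}
Let $Q\in\Bl(x)$ be a cone. Then there is a norm on $L(Q)$ such that
\[
\sfd_Q(a,a+v)=\|v\|,\qquad\forall a\in Q,\ v\in L(Q).
\]
In particular, if $Q=L(Q)$, then $(Q,\sfd_Q)$ is a normed space.
\end{lemma}

\begin{proof}
Let $a,b\in Q$ and $\theta\in[0,1]$. Passing to the limit in \eqref{eq:jensen}, we find $c\in Q$ with
\[
\sfd_Q(a,c)=\theta\,\sfd_Q(a,b),\qquad c\le(1-\theta)a+\theta b.
\]
Take $b=a+v$ with $v\in L(Q)$. By \eqref{eq:invariant} the point $a+\theta v$ belongs to $Q$. As distinct points of $Q$ are not comparable, $c=a+\theta v$. Thus $\sfd_Q(a,a+\theta v)=\theta\,\sfd_Q(a,a+v)$. Since $v$ is arbitrary, this identity extends to all $\theta\ge0$. By the triangle inequality and \eqref{eq:marked},
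\[
\big|\sfd_Q(a,a+v)-\sfd_Q(0,v)\big|=\frac1\theta\big|\sfd_Q(a,a+\theta v)-\sfd_Q(0,\theta v)\big|\le\frac{4|a|}{\theta},
\]
and we let $\theta\to\infty$. So $\sfd_Q(a,a+v)$ does not depend on $a$. On $L(Q)$ the distance is translation invariant and positively homogeneous, hence it is induced by a norm.
\end{proof}

\begin{lemma}[Existence of normed blow-ups]\label{lem:normed}
Let $Q\in\Bl(x)$ be a cone with $Q\ne L(Q)$. Then $\Bl(x)$ contains a normed space of dimension strictly greater than $\dim L(Q)$.
\end{lemma}

\begin{proof}
Pick $a\in Q\setminus L(Q)$. As $C(Q)$ is a convex cone, $C(Q_a)=T_aC(Q)$ contains the subspace $L(Q)+\R a$. Hence $\dim L(Q_a)>\dim L(Q)$, and $Q_a\in\Bl(x)$ by \eqref{eq:iterate}. After at most $m$ such steps we reach a blow-up $Q'$ with $Q'=L(Q')$. It is a normed space by Lemma \ref{lem:split}.
\end{proof}

\subsection{Normed blow-ups give manifold points}

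\begin{proposition}\label{prop:reg}
Let $x_i\to x\in U$ and $t_i\to0$. Suppose that $(X,t_i^{-1}\sfd,x_i)$ converges in the pointed Gromov-Hausdorff sense to a $k$-dimensional normed space $(V,\|\cdot\|,0)$. Then for every $\eps>0$ we have $x_i\in M^k_\eps$ for all large $i$.
\end{proposition}

\begin{proof}
A geodesic of length $4\rho$ issues from every point of $U$, so $k\ge1$. The norm of $V$ is differentiable on a dense set, and its differentials span $V^*$. Choose unit vectors $v_1,\dots,v_k$ at which it is differentiable, such that the differentials $-\xi_1,\dots,-\xi_k$ form a basis of $V^*$. Put $v_{k+j}:=-v_j$ and $\xi_{k+j}:=-\xi_j$. Below, $c$ denotes constants depending only on $V$ and on this basis. Note that
\begin{equation}\label{eq:onesided}
\|e\|\le c\max_{j\le2k}\xi_j(e),\qquad\forall e\in V.
\end{equation}

Fix $\eta\in(0,1/100)$. Choose $R\ge10+(1+\lambda)/\eta$ so large that
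\[
\big|\,\|Rv_j-z\|-R-\xi_j(z)\big|\le\eta\qquad\text{whenever }\|z\|\le6,\ j\le2k.
\]
Let $i$ be large and write $t:=t_i$ and $B_s:=B_s(x_i)$. Then $B_{2Rt}\subset U$, and there is a map $\varphi:B_{2Rt}\to V$ with $\varphi(x_i)=0$ which changes distances by at most $\eta t$ and whose image comes within $\eta t$ of every vector of norm at most $Rt$. Pick $q_j$ with $\|\varphi(q_j)-Rtv_j\|\le\eta t$ and put $g_j:=\sfd(q_j,\cdot)-Rt$. On $B_{5t}$ we have
\[
|g_j-\xi_j\circ\varphi|\le3\eta t,\qquad\sfd(q_j,\cdot)\ge(R-10)t.
\]
For a straight geodesic $\gamma:[0,T]\to B_{5t}$ with $t/4\le T\le2t$, put $e(\gamma):=(\varphi(\gamma_T)-\varphi(\gamma_0))/T$. Then $\big|\|e(\gamma)\|-1\big|\le4\eta$, and \eqref{eq:slope} gives
\begin{equation}\label{eq:upper}
\frac{g_j(\gamma_s)-g_j(\gamma_0)}{s}\le\xi_j(e(\gamma))+c\eta,\qquad\forall s\in(0,T],\ j\le2k.
\end{equation}
Define $\Psi:B_t\to V$ by $\xi_j\circ\Psi=g_j$ for $j\le k$.

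\smallskip
\emph{The map $\Psi$ is almost isometric.} Let $y,z\in B_t$ be distinct and put $\Delta_j:=(g_j(z)-g_j(y))/\sfd(y,z)$. Take straight geodesics of length $2t$, one from $y$ through $z$ and one from $z$ through $y$. Let $e$ and $e'$ be the associated vectors. By \eqref{eq:upper},
\[
-\xi_j(e')-c\eta\le\Delta_j\le\xi_j(e)+c\eta,\qquad\forall j\le2k.
\]
Applying \eqref{eq:onesided} to $-(e+e')$, we get $\|e+e'\|\le c\eta$. Hence
\begin{equation}\label{eq:twosided}
|\Delta_j-\xi_j(e)|\le c\eta\quad\forall j\le2k,\qquad\text{and so}\qquad\Big\|\frac{\Psi(z)-\Psi(y)}{\sfd(y,z)}-e\Big\|\le c\eta.
\end{equation}
We may assume $\eps\le1$. For $\eta$ small enough, \eqref{eq:twosided} shows that $\Psi$ is a $(1+\eps)$-bi-Lipschitz embedding.

\smallskip
\emph{The set $\Psi(B_{t/2})$ is open.} Let $y\in B_{t/2}$ and let $v\in V$ be a unit vector. Pick $w$ with $\|\varphi(w)-\varphi(y)-tv/3\|\le\eta t$, and let $\sigma$ be a straight geodesic from $y$ to $w$. Its length lies in $[t/4,t/2]$, it stays in $B_t$, and $\|e(\sigma)-v\|\le c\eta$. Take $z=\sigma_s$ with $s>0$, and let $\Delta_j$ and $e$ be as above. Applied to $\sigma$, \eqref{eq:upper} gives $\Delta_j\le\xi_j(v)+c\eta$ for all $j\le2k$. By \eqref{eq:twosided} and \eqref{eq:onesided} it follows that $\|e-v\|\le c\eta$. Thus, for $\eta$ small enough,
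\[
\|\Psi(\sigma_s)-\Psi(y)-sv\|\le s/2.
\]
Given $b\ne\Psi(y)$, we apply this with $v$ pointing from $\Psi(y)$ to $b$ and with $s$ small. We conclude that, for any $b\in V$, the function $\|\Psi-b\|$ vanishes at each of its local minima in $B_{t/2}$.

Now let $\bar B_r(y_0)\subset B_{t/2}$ and $\|b-\Psi(y_0)\|<r/4$. At points at distance $r$ from $y_0$ we have $\|\Psi-b\|>r/4$. So the minimum of $\|\Psi-b\|$ on the compact set $\bar B_r(y_0)$ is attained in the open ball, and $b\in\Psi(B_{t/2})$.
\end{proof}

\subsection{Conclusion of the proof}

\noindent\emph{Proof of Theorem \ref{thm:main}.} Item (i) follows from Propositions \ref{prop:charts} and \ref{prop:frontier} together with Lemma \ref{lem:retract}.

\medskip
\noindent\emph{Proof of (ii).} Let $x\in U$ and let $F^l$ be $\eps_l$-charts defined near $x$, with $\eps_l\to0$. Consider the charts $G^l:=(F^1,\dots,F^l)$. Let $Q^l$ be the cone given by Lemma \ref{lem:limits} for the frontier of $G^l$ at the point $G^l(x)$. By \eqref{eq:chart},
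\[
|G^l(y)-G^l(z)|\le2|F^1(y)-F^1(z)|.
\]
Hence the coordinate projections restrict to bijections $Q^{l+1}\to Q^l\to Q^1$. For $a\in Q^1$, denote by $g^l(a)$ the last block of coordinates of the point of $Q^l$ lying over $a$. The map $g^l$ is positively homogeneous, since $Q^l$ is a cone.

Any sequence $t_i\to0$ has a subsequence along which the marked sets $P_{x,t_i}$ of the chart $F^1$ converge. The limit is $Q^1$ with some distance $\sfd_\infty$. Passing to the limit in \eqref{eq:chart} for $F^l$ gives
\begin{equation}\label{eq:limitmetric}
(1-\eps_l)\,\sfd_\infty(a,b)\le|g^l(a)-g^l(b)|\le(1+\eps_l)\,\sfd_\infty(a,b),\qquad\forall a,b\in Q^1.
\end{equation}
Thus $\sfd_\infty(a,b)=\lim_l|g^l(a)-g^l(b)|$. This does not depend on the sequence, and it satisfies $\sfd_\infty(sa,sb)=s\,\sfd_\infty(a,b)$ for $s>0$. So (ii) holds with $T_xX=(Q^1,\sfd_\infty,0)$.

\medskip
\noindent\emph{Proof of (iii).} For a chart $F$ and a point $x$ of its domain, put $k_F(x):=\dim L(P_{F(x)})$. Then $\dim N_{F(x)}C(P)=m-k_F(x)$. Countably many of the sets $D$ cover the domain of $F$ with their interiors. So Lemma \ref{lem:singular}, with $p=\max\{m-k,0\}$, shows that
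\begin{equation}\label{eq:strata}
\{x:\ k_F(x)\le k\}\quad\text{is countably $k$-rectifiable.}
\end{equation}
Choose a countable family of charts, closed under concatenation, such that for each $l\ge1$ the domains of its $1/(4l)$-charts cover $U$. Let $E$ be the union of the sets \eqref{eq:strata} over this family. It is countably $k$-rectifiable.

For $x\in U\setminus E$, repeat the construction in (ii) with charts from the family. Then $\dim L(Q^l)\ge k+1$ for all $l$. The projection $Q^{l+1}\to Q^l$ is a bijection, and it maps $L(Q^{l+1})$ linearly into $L(Q^l)$. So the dimensions of these subspaces are eventually constant. For large $l$ they are therefore all identified with a single vector space $V$, and they define the same action of $V$ on $Q^1$. This action preserves the differences $g^l(a)-g^l(b)$. Letting $l\to\infty$ in \eqref{eq:limitmetric}, we see that it is isometric. By Lemma \ref{lem:split} it is an action by translations. It remains to restrict it to a $(k+1)$-dimensional subspace.

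\medskip
\noindent\emph{Proof of (iv).} The set $M_\eps$ is open by definition. Let $x\in U$ and fix a chart near $x$. Lemmas \ref{lem:split} and \ref{lem:normed}, applied to the cone $P_{F(x)}$, show that $\Bl(x)$ contains a normed space. By Proposition \ref{prop:reg}, $x$ is a limit of points of $M_\eps$.

If $T_xX$ is normed, Proposition \ref{prop:reg} with $x_i=x$ gives $x\in M_\eps$ for every $\eps$. Conversely, let $x\in\bigcap_\eps M_\eps$. For every $\eps$ the space $T_xX$ is then $(1+\eps)$-bi-Lipschitz to a normed space, whose dimension does not depend on $\eps$. By compactness of the Banach-Mazur compactum and the Arzel\`a-Ascoli theorem, $T_xX$ is isometric to a normed space.

\medskip
\noindent\emph{Proof of (v).} By Proposition \ref{prop:reg}, every normed blow-up has dimension at most $n$. So Lemmas \ref{lem:split} and \ref{lem:normed} give the following for any blow-up $Q$ which is a cone:
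\begin{equation}\label{eq:rigid}
\dim L(Q)\le n,\quad\text{and if equality holds, then $(Q,\sfd_Q)$ is an $n$-dimensional normed space.}
\end{equation}
Thus $T_xX$ is an $n$-dimensional normed space unless $k_F(x)\le n-1$. We conclude by \eqref{eq:strata}.

\medskip
\noindent\emph{Proof of (vi).} By a finite covering, we may assume that $K$ lies in the interior of a set $D$ as in Proposition \ref{prop:frontier}. Repeating coordinates if necessary, we may also assume that $m\ge n$. For $x\in K$ put $N_x:=N_{F(x)}C(P)$. We claim that
\begin{equation}\label{eq:claim}
\inf_{x\in K}a_{m-n}(N_x)>0\qquad\text{and}\qquad\inf_{x\in K\setminus M^n_\eps}a_{m-n+1}(N_x)>0.
\end{equation}

Suppose that $x_i\in K$ and $a_p(N_{x_i})\to0$ for some $p$. Passing to a subsequence, we have $x_i\to x\in K$, and the cones $P_{F(x_i)}$ converge to a cone $Q$. Choose $t_i\to0$ so fast that the sets $P_{x_i,t_i}$ converge to $Q$ as well. Along a further subsequence they converge as marked sets, so that $Q\in\Bl(x)$.

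By Lemma \ref{lem:limits}, the convex cones $C_i:=C(P_{F(x_i)})$ converge to $C(Q)$. The polar of $C_i$ is $N_{x_i}$. Let $\xi$ belong to the polar $N$ of $C(Q)$, and let $w_i$ be its Euclidean projection onto $C_i$. Then $\xi-w_i\in N_{x_i}$ and $|w_i|_2^2=\xi\cdot w_i$. Every cluster point $w$ of the bounded sequence $(w_i)$ lies in $C(Q)$, so $|w|_2^2=\xi\cdot w\le0$. Hence $w_i\to0$, and each element of $N$ is a limit of elements of $N_{x_i}$. It follows that $a_p(N)=0$, that is,
\[
\dim L(Q)=m-\dim N\ge m-p+1.
\]
For $p=m-n$ this contradicts \eqref{eq:rigid}. For $p=m-n+1$, \eqref{eq:rigid} shows that $Q$ is an $n$-dimensional normed space. Proposition \ref{prop:reg} then gives $x_i\in M^n_\eps$ for large $i$. This proves \eqref{eq:claim}.

Since $F$ is bi-Lipschitz, the two bounds on $\#A$ follow from \eqref{eq:claim} and Lemma \ref{lem:singular}. They imply that $\HH^n(K)<\infty$ and $\HH^{n-1}(K\setminus M^n_\eps)<\infty$. In particular the Hausdorff dimension of $X$ is at most $n$. It is at least $n$ by Szpilrajn's inequality between Hausdorff and topological dimension \cite[Chapter VII]{HW}.
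\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AAC} G.~Alberti, L.~Ambrosio and P.~Cannarsa, \emph{On the singularities of convex functions}, Manuscripta Math. 76 (1992), 421--435.

\bibitem{AKP} S.~Alexander, V.~Kapovitch and A.~Petrunin, \emph{Alexandrov geometry: foundations}, Graduate Studies in Mathematics 236, American Mathematical Society, 2024.

\bibitem{AK} R.~D.~Anderson and V.~L.~Klee, \emph{Convex functions and upper semi-continuous collections}, Duke Math. J. 19 (1952), 349--357.

\bibitem{Andreev} P.~D.~Andreev, \emph{Proof of the Busemann conjecture for $G$-spaces of nonpositive curvature}, St. Petersburg Math. J. 26 (2015), 193--206.

\bibitem{Ber} V.~N.~Berestovskii, \emph{The finite-dimensionality problem for Busemann $G$-spaces}, Siberian Math. J. 18 (1977), 159--161.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

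\bibitem{BGP} Yu.~Burago, M.~Gromov and G.~Perelman, \emph{A.~D.~Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992), no.~2, 1--58.

\bibitem{CC} J.~Cheeger and T.~H.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997), 406--480.

\bibitem{DL} D.~Descombes and U.~Lang, \emph{Convex geodesic bicombings and hyperbolicity}, Geom. Dedicata 177 (2015), 367--384.

\bibitem{Dress} A.~W.~M.~Dress, \emph{Trees, tight extensions of metric spaces, and the cohomological dimension of certain groups}, Adv. Math. 53 (1984), 321--402.

\bibitem{FG} T.~Fujioka and S.~Gu, \emph{Topological regularity of Busemann spaces of nonpositive curvature}, preprint, 2025.

\bibitem{FT} T.~Fujioka and K.~Tashiro, \emph{Busemann and MCP}, preprint, arXiv:2602.05740.

\bibitem{GMR} N.~Gigli, A.~Mondino and T.~Rajala, \emph{Euclidean spaces as weak tangents of infinitesimally Hilbertian metric measure spaces with Ricci curvature bounded below}, J. Reine Angew. Math. 705 (2015), 233--244.

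\bibitem{HY} B.-X.~Han and L.~Yin, \emph{Weak quadruple comparison and structure theory beyond Alexandrov geometry}, preprint, arXiv:2606.22777.

\bibitem{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem{IL} S.~Ivanov and A.~Lytchak, \emph{Rigidity of Busemann convex Finsler metrics}, Comment. Math. Helv. 94 (2019), 855--868.

\bibitem{Kleiner} B.~Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999), 409--456.

\bibitem{LN} A.~Lytchak and K.~Nagano, \emph{Geodesically complete spaces with an upper curvature bound}, Geom. Funct. Anal. 29 (2019), 295--342.

\bibitem{Ohta07} S.~Ohta, \emph{Convexities of metric spaces}, Geom. Dedicata 125 (2007), 225--250.

\bibitem{Ohta09} S.~Ohta, \emph{Uniform convexity and smoothness, and their applications in Finsler geometry}, Math. Ann. 343 (2009), 669--699.

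\bibitem{RW} R.~T.~Rockafellar and R.~J.-B.~Wets, \emph{Variational analysis}, Springer, 1998.

\end{thebibliography}

\end{document}
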